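\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{con}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\av}[1]{\langle #1\rangle}

\title{Poisson statistics in mixed and integrable geodesic flows}
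\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the local statistics of Laplace eigenvalues on closed surfaces whose geodesic flow has invariant tori.

Berry and Robnik conjectured that, for a generic system, the tori contribute a Poisson process that is independent of the rest of the spectrum. We prove this for random $C^\infty$ metrics in any conformal class and for KAM tori with a fold caustic. No assumption is made on the remaining dynamics.

Applied to surfaces of revolution, the same argument proves the Berry--Tabor conjecture for random $C^\infty$ metrics of that class. In both results we obtain the whole limiting point process, the average is taken over the energy alone, and convergence holds in probability with respect to the metric.
\end{abstract}

\section{Introduction}

Quantum chaos predicts that the fine structure of a spectrum records the character of the classical flow. In this paper we consider the part of this prediction that concerns invariant tori. We first fix the statistics to be studied.

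Let $(M,g)$ be a closed surface, and let $E_1\le E_2\le\ldots$ be the eigenvalues of its non-negative Laplacian $\Delta$. By Weyl's law their mean density is $\operatorname{Area}(M)/4\pi$. For $h>0$, choose $E$ uniformly in $[h^{-2},2h^{-2}]$, and denote by $\cL_h(g)$ the law of the point process
\begin{equation}
\sum_j\delta_{E_j-E}.
\end{equation}
The following two conjectures describe $\cL_h(g)$ as $h\to0$. Both are understood after allowing for multiplicities forced by symmetry.

\begin{con}[Berry--Tabor \cite{BT}]\label{BTcon}
For a generic completely integrable system, the limiting process is Poisson.
\end{con}

\begin{con}[Berry--Robnik \cite{BR}, regular component]\label{BRcon}
For a generic system, the limiting process is a superposition of two independent processes. One of them is Poisson, with intensity given by the phase space volume of the invariant tori.
\end{con}

The full prediction of \cite{BR} adds that each chaotic component contributes random matrix statistics. We say nothing about that part.

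Most rigorous work on Conjecture \ref{BTcon} concerns correlations of low order. The pair correlation is Poissonian for almost every flat $2$-torus by Sarnak \cite{sarnak}, and under a Diophantine condition by Eskin, Margulis and Mozes \cite{EMM}. VanderKam \cite{vanderkam} treated higher correlations, up to an order limited by the dimension of the torus. Zelditch \cite{zelditch} studied pair correlations in families of integrable quantum maps. The complete Poisson law was obtained by Sinai \cite{sinai} and Major \cite{major} in a lattice point model, but their random energy curves are not twice differentiable. See \cite{marklof} for a survey. We are not aware of a proof of the complete law for a class of smooth metrics, nor of a proof of the independence in Conjecture \ref{BRcon} for any non-integrable geodesic flow.

We now specify the tori. Write $p=|\xi|_g^2$ and $\iota(x,\xi)=(x,-\xi)$. If $\cC$ is a set of polar angles, $\Gamma_\cC\subset\R^2\setminus0$ denotes the cone over it.

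\begin{defn}\label{family}
A \emph{KAM family} consists of an open sector $\Gamma\subset\R^2\setminus0$, a homogeneous symplectic embedding $\chi:\T^2\times\Gamma\to T^*M\setminus0$, and a compact set $\cC$ of angles in $\Gamma$, with the following properties.
\begin{enumerate}
\item We have $p\circ\chi=K(I)+R(\theta,I)$, where $K>0$ and $R$ are homogeneous of degree two, and $R$ vanishes to infinite order on $\T^2\times\Gamma_\cC$.
\item There are $\gamma>0$ and $\tau\ge1$ such that $|k\cdot\nabla K(I)|\ge\gamma|k|^{-\tau}$ whenever $k\in\Z^2\setminus0$, $I\in\Gamma_\cC$ and $K(I)=1$.
\item For each $s\in\cC$, the projection to $M$ of the invariant torus $\Lambda_s=\chi(\T^2\times\Gamma_{\{s\}})\cap S^*M$ has a fold point.
\end{enumerate}
\end{defn}

The first two properties are the normal form in which KAM theory is used to build quasimodes \cite{colin,lazutkin,popov}. The third says that the torus has an ordinary caustic. Families of positive volume occur around elliptic closed geodesics with non-degenerate twist. They fill most of $S^*M$ for small perturbations of a convex surface of revolution satisfying the twist condition.

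We call a torus \emph{symmetric} if $\iota\Lambda_s=\Lambda_s$. Let $v_1$ and $v_2$ be the largest volumes in $\{p\le1\}$ that can be filled by the cones over symmetric and non-symmetric tori respectively, using countably many KAM families. Set
\begin{equation}
\rho(g)=(\rho_1,\rho_2)=(2\pi)^{-2}\,(v_1,\tfrac12v_2).
\end{equation}
Time reversal pairs the non-symmetric tori and doubles their quasi-eigenvalues. We therefore let $\cP_\rho$ be the law of $\Xi_1+2\Xi_2$, where $\Xi_1,\Xi_2$ are independent Poisson processes of intensities $\rho_1,\rho_2$.

For a law $\cL$ and $\phi\ge0$, write $\hat\cL(\phi)=\int\exp(-\int\phi\,d\Xi)\,d\cL(\Xi)$. Thus
\begin{equation}
\hat\cP_\rho(\phi)=\exp\Big(-\sum_{n=1,2}\rho_n\int(1-e^{-n\phi})\Big).
\end{equation}
Fix a sequence $\phi_k\in C^1_c([-k,k])$, $\phi_k\ge 0$, that is dense among the non-negative functions in $C_c(\R)$. Then $d(\cL,\cL')=\sum_{k\ge1}2^{-k}|\hat\cL(\phi_k)-\hat\cL'(\phi_k)|$ metrises weak convergence \cite{kallenberg}. We measure the failure of Conjecture \ref{BRcon} by
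\begin{equation}
D(\cL,\rho)=\inf_\nu d(\cL,\cP_\rho*\nu),
\end{equation}
where $\nu$ ranges over laws of point processes and $*$ denotes independent superposition. Note that $D\le1$, and that $D$ is Lipschitz in each argument.

Finally, fix a smooth metric $g_0$ and real functions $e_k$ whose span is dense in $C^\infty(M)$. A \emph{random metric} is
\begin{equation}\label{random}
g=e^{-f}g_0,\qquad f=\sum_kX_ke_k,
\end{equation}
where the $X_k$ are independent, have absolutely continuous laws, and are such that the series converges almost surely in $C^\infty(M)$. The coefficients may decay as fast as we please.

We can now state our main results.

\begin{thm}\label{main}
For every random metric \eqref{random}, we have $D(\cL_h(g),\rho(g))\to0$ in probability as $h\to0$.
\end{thm}

\begin{thm}\label{revolution}
Let $g_0$ be the round metric on $S^2$. In \eqref{random}, suppose instead that the $e_k$ are invariant under rotation about a fixed axis, and that their span is dense among such smooth functions. Then
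\[
d\big(\cL_h(g),\cP_{(0,\operatorname{Area}(S^2,g)/8\pi)}\big)\to0\quad\text{in probability.}
\]
Equivalently, the eigenvalues of positive angular momentum have Poisson statistics.
\end{thm}

\begin{cor}\label{ae}
For almost every metric \eqref{random}, there is a set of positive integers $j$ of upper density one along which every limit of $\cL_{2^{-j/2}}(g)$ has the form $\cP_{\rho(g)}*\nu$. For such a limit, the probability that an interval $\mathcal I$ is empty factorises as
\begin{equation}\label{void}
e^{-(\rho_1+\rho_2)|\mathcal I|}\,\nu(\mathcal I\text{ is empty}).
\end{equation}
\end{cor}

Formula \eqref{void} is the form in which Berry and Robnik made their prediction.

\begin{remark}
We do not prove almost sure convergence along all $h\to0$. Tori without a fold, such as the graphs in a nearly flat torus, are not counted in $\rho(g)$. Their eigenvalues are left in $\nu$.
\end{remark}

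Our strategy comes from the thesis of Gomes \cite{gomes}, which develops an argument of Hassell \cite{hassell}. There one finds a perturbation under which the quasi-eigenvalues and the other eigenvalues move at different speeds, and concludes that they cannot stay together for most values of the parameter. Gomes and Hassell \cite{GH} also compared the speeds of quasi-eigenvalues on different tori. These works use the idea to localise eigenfunctions. We use it with many parameters, chosen so that small groups of tori move independently while the rest of the spectrum stands almost still.

In Section 2 we construct the quasimodes, allowing for small perturbations of the metric, and count their quasi-eigenvalues.

In Section 3 we construct the perturbations. A function oscillating rapidly across a caustic has negligible integral along any geodesic that is not tangent to its level curves. It therefore acts on a chosen set of tori and on almost nothing else.

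In Section 4 we move the quasi-eigenvalues twice. A perturbation of size $h^{1+\kappa}$ breaks up clusters. A perturbation of size $h^2$ then displaces the quasi-eigenvalues independently, which makes them Poissonian. The second step is a finite form of the classical theorem on random translations of point sets \cite{doob}.

In Section 5 we show that the second perturbation hardly moves the other eigenvalues. This uses the averaging method of Weinstein \cite{weinstein}, and it is the source of the independence.

Section 6 completes the proofs, using the fact that neither perturbation can be detected by the law of a random metric.

\section{Quasimodes}

In Sections 2--5 the metric $g$ is arbitrary and fixed. We use the semiclassical calculus of \cite{zworski}, with $\Op(B)$ self-adjoint for real $B$. The Laplacian of $e^{-f}g$ is unitarily equivalent to
\[
\Delta_f=e^{f/2}\Delta e^{f/2}\quad\text{on }L^2(M,g).
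\]

\begin{lem}\label{choice}
Given $\epsilon>0$, there are finitely many KAM families, with angle sets $\cC_i$, unions of tori $\cK_i$ and multiplicities $n_i\in\{1,2\}$, such that:
\begin{enumerate}
\item each $\cC_i$ is perfect and totally disconnected;
\item if $n_i=1$ then every torus in $\cK_i$ is symmetric, and if $n_i=2$ then $\cK_i\cap\iota\cK_i=\emptyset$;
\item the sets $\cK_i\cup\iota\cK_i$ are pairwise disjoint;
\item the numbers $r_n=\sum_{n_i=n}\operatorname{area}\{I\in\Gamma_{\cC_i}:K(I)\le1\}$ satisfy $|r-\rho(g)|<\epsilon$.
\end{enumerate}
\end{lem}

\begin{proof}
The flow on each torus is minimal, so any two of the tori are equal or disjoint. Symmetry is a closed condition on $s$, and a non-symmetric torus has a neighbourhood disjoint from its image under $\iota$. We can thus realise $\rho(g)$ by countably many Borel sets of angles satisfying the second and third conditions. Keep finitely many of them, and approximate each from inside by a perfect, nowhere dense compact set.
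\end{proof}

We fix these families and usually omit the index $i$. Set
\[
\cC=\bigsqcup_i\cC_i,\qquad \cK=\bigcup_i(\cK_i\cup\iota\cK_i).
\]
Angles from different families are declared to be at distance $1$. Let $\sigma$ be the measure on $\cC$ given by $\sigma(Q)=\operatorname{area}\{I\in\Gamma_Q:K\le1\}$. For $W\in C^\infty(M)$, let $\av W(s)$ be the mean over $\theta$ of $W\circ\chi$ on the ray of angle $s$. This is a smooth function of all angles $s$ in $\Gamma$.

With $\gamma,\tau$ common to all the families, we put
\begin{equation}
b=\frac1{\tau+3},\qquad b'=\frac b{\tau+1},
\end{equation}
and we fix a rational number $\kappa\in(0,b')$. Divide the circle into equal arcs of length comparable to $h^{1-b}$, and for each family retain the arcs that meet $\cC_i$. The index set $\cM$ is the disjoint union over the families of the points $m\in\Z^2+\vartheta/4$ whose angle $s_m$ lies in a retained arc and for which $1/8\le K(hm)\le5$. Here $\vartheta\in\Z^2$ is the Maslov class. We write $n_m$ for the multiplicity of the family of $m$, and $\tilde\cM$ for $\cM$ with each point listed $n_m$ times.

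\begin{prop}\label{quasi}
Let $f=h^{1+\kappa}W$, where $W$ lies in a bounded subset of a finite dimensional space of smooth real functions. There are numbers $\mu_m=K(m)+O(1)$, independent of $W$, and an isometry $J:\ell^2(\tilde\cM)\to L^2(M)$, such that
\begin{equation}\label{intertwine}
\|\Delta_fJ-J\diag(\mu'_m)\|=O(h^\kappa),\qquad
\mu'_m:=\mu_m+h^{\kappa-1}K(hm)\av W(s_m).
\end{equation}
Moreover, suppose that $B\in C_c^\infty(T^*M)$ and a continuous function $\beta(I)$ satisfy $|B\circ\chi-\beta|\le\epsilon_1$ and $|B\circ\iota\circ\chi-\beta|\le\epsilon_1$ on $\T^2\times\Gamma_\cC$. Then
\begin{equation}\label{egorov}
\|\Op(B)J-J\diag(\beta(hm))\|\le C\epsilon_1+o(1).
\end{equation}
Both estimates are uniform in $W$.
\end{prop}

\begin{proof}
We use the standard quantisation of $\chi$ (\cite{colin}, \cite[Section 1]{popov}, \cite[Section 5.2]{gomes}). It provides a flat line bundle over $\T^2$, whose sections have the orthogonal basis $e^{im\cdot\theta}$, $m\in\Z^2+\vartheta/4$, and a Fourier integral operator $U$ from these sections to $L^2(M)$. The operator $U$ is microlocally unitary over a prescribed compact subset of $\T^2\times\Gamma$. On that set $U^*\Op(B)U=\Op(B\circ\chi)+O(h)$, and $U^*h^2\Delta U$ has principal symbol $K+R$ and zero subprincipal symbol. Hence, microlocally,
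\[
U^*\Delta_fU=h^{-2}\Op(K+R)+\Op(B_0)+h^{\kappa-1}\Op(B_1)+O(h^\kappa),
\]
where $B_1=(pW)\circ\chi$ and $B_0$ does not depend on $W$.

Call a symbol \emph{flat} if it vanishes to infinite order on $\T^2\times\Gamma_\cC$. Take an even cutoff $\psi_0$, equal to $1$ near $0$ and supported in $(-\gamma/4,\gamma/4)$. In terms of the Fourier coefficients $B_{j,k}$ of $B_j$, set
\[
a_j=-\sum_{k\ne0}\frac{1-\psi_0(|k|^\tau k\cdot\nabla K)}{ik\cdot\nabla K}\,B_{j,k}(I)e^{ik\cdot\theta}.
\]
This series converges in $C^\infty$. By the Diophantine condition, $\nabla K\cdot\partial_\theta a_j+B_j-B_{j,0}$ is flat in the region $K>1/16$.

Conjugate by $e^{iA}$, where $A=\Op(ha_0+h^\kappa a_1)$. The first commutator with $h^{-2}\Op(K+R)$ replaces each $B_j$ by $B_{j,0}$, up to flat symbols. All other commutators are $O(h^\kappa)$. Since $hm$ lies within $O(h^{1-b})$ of $\Gamma_\cC$, a flat symbol acts as $O(h^\infty)$ on the span of the $e^{im\cdot\theta}$ with $m\in\cM$. So the normalised functions $Ue^{iA}e^{im\cdot\theta}$ satisfy \eqref{intertwine}, with $\mu_m=K(m)+B_{0,0}(hm)$.

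When $n_m=2$ we also include their complex conjugates. These have the same quasi-eigenvalues and are microlocalised on $\iota\cK_i$. By Lemma \ref{choice}, the resulting map $J_0$ satisfies $J_0^*J_0=1+O(h^\infty)$, and we take $J=J_0(J_0^*J_0)^{-1/2}$.

Finally, \eqref{egorov} follows from Egorov's theorem, the estimate $e^{iA}=1+O(h^\kappa)$, and the bound for the norm of an operator by the supremum of its symbol.
\end{proof}

We next count the $\mu_m$. For a retained arc $\Sigma$, let $|\Sigma|\asymp h^{1-b}$ be the area of $\Gamma_\Sigma\cap\{K\le1\}$.

\begin{lem}\label{count}
Uniformly for $1/4\le h^2E\le4$ and $0\le\Lambda\le h^{-1}$, we have
\begin{equation}
\#\{m\in\cM:s_m\in\Sigma,\ E\le\mu_m\le E+\Lambda\}=|\Sigma|\Lambda+O(h^{b'-b}).
\end{equation}
\end{lem}

\begin{proof}
The region $\Gamma_\Sigma\cap\{E\le K\le E+\Lambda\}$ has area $|\Sigma|\Lambda$ and diameter $O(h^{-b})$. On it, $K$ is affine up to an error $O(h^{-2b})$. The gradient has size comparable to $h^{-1}$ and is parallel to a vector $\omega$ satisfying the Diophantine condition.

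The points to be counted are therefore squeezed between two parallelograms. These have length $N\asymp h^{-b}$ in the direction $\omega^\perp$ and width $O(1)$, and they differ from the region by $O(1)$ in length and $O(h^{1-2b})$ in width.

Suppose that $|\omega_1|\ge|\omega_2|$, and count the lattice points row by row. The error is $O(1+ND_N)$, where $D_N$ is the discrepancy of the first $N$ multiples of $\omega_2/\omega_1$. The Erd\H os--Tur\'an inequality \cite{KN} gives $D_N\le C(H^{-1}+H^\tau/N)$ for every $H\ge1$. Hence $D_N=O(N^{-1/(\tau+1)})$, and the claim follows.
\end{proof}

Since $\kappa<b'$, the main term dominates when $\Lambda$ is a fixed multiple of $h^{\kappa-1}$. The retained arcs shrink to $\cC$. So for continuous $G$ of compact support,
\begin{equation}\label{equi}
h^{1-\kappa}\sum_{m\in\cM}G\big(h^{1-\kappa}(\mu_m-E),s_m\big)\longrightarrow\iint G(u,s)\,du\,d\sigma(s),
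\end{equation}
uniformly for $1\le h^2E\le2$.

\section{Perturbations at a caustic}

Let $X$ generate the geodesic flow $\Phi^t$ on $S^*M$, and let $Y$ generate rotation in the fibres. Near a family, the angle $s$ is a smooth function on $S^*M$ with $ds\neq0$.

\begin{lem}\label{caustic}
For each $s_0\in\cC_i$ there is a coordinate rectangle $\Omega\subset M$, with coordinates $(x,y)$, having the following properties. The set $\cT=\{Xy=0\}\subset S^*\Omega$ consists of two sheets $\cT_+$ and $\iota\cT_+$, on which $X^2y\ne0$. For $s\in\cC_i$ near $s_0$, the curve $\cT_+\cap\{y=s\}$ is nonempty and equals $\cT_+\cap\Lambda_s$.
\end{lem}

\begin{proof}
At a fold point of $\Lambda_{s_0}$ we have $Ys=0$ and $Y^2s\ne0$. Nearby, $\{Ys=0\}$ is a graph over an open set $\Omega\subset M$. We define $y$ on $\Omega$ to be the value of $s$ on this graph, so that $dy\ne0$. At a point of the graph with $y\in\cC_i$ we have $Xs=0$, and hence $Xy=0$. Let $\cT_+$ be the sheet of $\cT$ through the fold point. Then $\cT_+\cap\{y=s\}\subset\Lambda_s$ for $s\in\cC_i$.

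At the fold point, $Y$ is tangent to $\Lambda_{s_0}$, on which $Xs$ vanishes. Thus $XYs=[X,Y]s$ there. This is nonzero, because $X,Y,[X,Y]$ form a frame and $Xs=Ys=0$. Taylor's theorem in the fibre gives $y-s=q\,(Ys)^2$ with $q\ne0$. Differentiating twice along the geodesic, we find $X^2y=2q(XYs)^2\ne0$.

In particular, $X$ is transverse to $\cT_+$, so $s$ restricts to a submersion on $\cT_+$. In the coordinates $(x,y)$ we have $s(x,s_0)=s_0$, and so $\partial_ys\ne0$. After shrinking $\Omega$, the map $y\mapsto s(x,y)$ is injective for each $x$. This gives the reverse inclusion.
\end{proof}

Splitting each $\cC_i$ into finitely many open and closed pieces, we may assume that one rectangle serves a whole family. Fix a nonzero bump function $\chi_0(x)\ge0$. For a complex cutoff $\psi(y)$ supported close to $\cC_i$, and for large $\lambda$, consider
\begin{equation}
v=\lambda^{1/2}\chi_0(x)\psi(y)e^{i\lambda y}.
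\end{equation}
We take the support of $\psi$ so close to $\cC_i$ that the part of $\cT$ over it misses $\cK_j\cup\iota\cK_j$ for $j\ne i$. If $n_i=2$, we also require that the corresponding part of $\iota\cT_+$ misses $\cK_i$. Both are possible by compactness.

Fix a probability density $\varpi\in C_c^\infty(0,1)$, and write $v^\sharp=\int\varpi(t)\,v\circ\Phi^t\,dt$. By Lemma \ref{caustic}, the critical points of $y$ along geodesics are non-degenerate. Stationary phase gives, uniformly in $\zeta\in S^*M$,
\begin{equation}\label{stationary}
v^\sharp(\zeta)=\sum_{t:\ \Phi^t\zeta\in\cT}\varpi(t)\,\big(q_0\,\psi(y)e^{i\lambda y}\big)(\Phi^t\zeta)+O(\lambda^{-1}).
\end{equation}
The number of terms is bounded, and $q_0=\sqrt{2\pi}\,e^{\pm i\pi/4}\chi_0|X^2y|^{-1/2}$ with a fixed sign.

On $\Lambda_s$, for $s\in\cC_i$, every critical value is exactly $s$. Since $v$ and $v^\sharp$ have the same mean on an invariant torus, we obtain
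\begin{equation}\label{mean}
\av v(s)=e^{i\lambda s}\big(c_0(s)\psi(s)+O(\lambda^{-1})\big)\qquad(s\in\cC_i),
\end{equation}
where $c_0$ is Lipschitz and nowhere zero. The amplitudes in the stationary phase expansion depend smoothly on $\zeta$, so the error in \eqref{mean} may be measured in the Lipschitz norm on $\cC_i$. On the other families, $\av v=O(\lambda^{-1})$.

We now construct the two perturbations.

\begin{prop}\label{Wprop}
There are real functions $W_0,\ldots,W_N\in C^\infty(M)$ such that
\[
s\mapsto[\av{W_0}(s):\ldots:\av{W_N}(s)]\in\mathbb{RP}^N
\]
is injective on $\cC$ and has nonzero derivative at each point of $\cC$.
\end{prop}

\begin{proof}
Take $W_0=1$. Given $s\ne s'$ in $\cC$, choose $\psi$ supported near $s$ with $\psi(s)=1$. For large $\lambda$, the real or imaginary part of $v$ separates $s$ from $s'$.

As $\cC$ is perfect, \eqref{mean} also determines the derivative of $\av v$ at $s$. This derivative is $i\lambda e^{i\lambda s}c_0(s)+O(1)$, which is nonzero. By compactness, finitely many of these functions suffice.
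\end{proof}

Put $w(I)=K(I)\big(\av{W_j}(s)\big)_{j=0}^N$, where $s$ is the angle of $I$. On a neighbourhood of $\Gamma_\cC\cap\{1/4\le K\le4\}$ we then have
\begin{equation}\label{bilip}
|w(I)-w(I')|\asymp|I-I'|
\end{equation}
within each family. The vectors $w(I)$ and $w(I')$ are linearly independent whenever their angles are distinct points of $\cC$.

\begin{prop}\label{Vprop}
Let $\cC$ be partitioned into finitely many open and closed cells $Q_a$, each inside one family, and let $\eta>0$. There are $\lambda>0$ and complex functions $V_a\in C^\infty(M)$ such that, whenever all $|z_a|\le1$, the function $V=\sum_a\operatorname{Re}(z_aV_a)$ satisfies
\begin{equation}\label{Vbounds}
\big|\av V(s)-\operatorname{Re}(z_ae^{i\lambda s})\big|<\eta\quad(s\in Q_a),\qquad
\int_{S^*M\setminus\cK}|V^\sharp|^2<\eta.
\end{equation}
\end{prop}

\begin{proof}
Choose cutoffs $\psi_a$ supported near $Q_a$, with $|c_0\psi_a-1|<\eta/2$ on $Q_a$ and $|\psi_a|\le C$. Within each family we take their supports to be disjoint. By outer regularity, we can make the total length $\ell$ of the sets $\operatorname{supp}\psi_a\setminus Q_a$ as small as we like, without changing $C$. Let $V_a$ be the function $v$ associated with $\psi_a$. The first estimate follows from \eqref{mean} for large $\lambda$.

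By \eqref{stationary}, $|V^\sharp|\le C+O(\lambda^{-1})$. Moreover, $V^\sharp(\zeta)=O(\lambda^{-1})$ unless the unit geodesic segment from $\zeta$ meets $\cT$ over the support of some $\psi_a$. If it meets $\cT$ where $y\in Q_a$, then $\zeta\in\cK$ by Lemma \ref{caustic}. The remaining such $\zeta$ have volume $O(\ell)$. Choosing first $\ell$ and then $\lambda$ proves the second estimate.
\end{proof}

\begin{remark}\label{dense}
The conclusions of both propositions survive $C^\infty$-small changes of the $W_j$ and $V_a$. We can therefore take the $W_j$, and the real and imaginary parts of the $V_a$, to be rational linear combinations of the $e_k$.
\end{remark}

\section{Results on quasi-eigenvalue flow}

Let $\alpha\in\R^{N+1}$ be random, with a fixed smooth density of compact support, and put $W=\sum\alpha_jW_j$. The quasi-eigenvalues in \eqref{intertwine} become
\begin{equation}
\mu'_m=\mu_m+h^{\kappa-1}\alpha\cdot w(hm).
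\end{equation}
Throughout, $E$ is uniform in $[h^{-2},2h^{-2}]$ and independent of $\alpha$. We first rule out clusters coming from nearby tori.

\begin{prop}\label{pairs}
Fix $L\ge1$ and $0<\delta<1$. The expected number of pairs $m\ne m'$ with $|s_m-s_{m'}|\le\delta$ and $\mu'_m,\mu'_{m'}\in[E-L,E+L]$ is at most $C_L\delta+o(1)$.
\end{prop}

\begin{proof}
There are $O(h^{-2})$ indices $m$. For any $\alpha$, each $\mu_m'$ lies in the window with probability at most $2Lh^2$. It therefore suffices to show, for fixed $m$ with $1/2\le K(hm)\le3$, that
\begin{equation}\label{pairsum}
\sum_{m'}\mathbb P_\alpha\big(|\mu'_m-\mu'_{m'}|\le2L\big)\le C_L\delta+o(1),
\end{equation}
where the sum is over $m'$ in the same family with $0<|m-m'|\le C\delta/h$.

Write $R_1=|m-m'|$. By \eqref{bilip}, the random part of $\mu'_m-\mu'_{m'}$ has size $O(h^\kappa R_1)$ and has a density bounded by $Ch^{-\kappa}/R_1$.

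Suppose first that $R_1\le h^{-b}$. Taylor's theorem and the Diophantine condition give
\[
|\mu_m-\mu_{m'}|\ge ch^{-1}R_1^{-\tau}-Ch^{-2b}\ge ch^{-3b}-Ch^{-2b}.
\]
These $m'$ contribute nothing for small $h$.

Now consider a dyadic range of values $R_1>h^{-b}$. Only indices with $|\mu_m-\mu_{m'}|\le C_Lh^\kappa R_1$ can contribute, and they lie in $O(R_1h^b)$ arcs. By Lemma \ref{count}, their number is $O(h^{1+\kappa}R_1^2+h^{b'}R_1)$. Each has probability $O(h^{-\kappa}/R_1)$. The range thus contributes $O(hR_1+h^{b'-\kappa})$, and summing over the $O(\log(1/h))$ ranges gives \eqref{pairsum}.
\end{proof}

\begin{prop}\label{variance}
Let $\zeta_e\ge0$, $e\in[1,2]$, be a continuous family of continuous functions supported in a fixed compact interval. With $e=h^2E$ and $n\in\{1,2\}$, we have
\begin{equation}
\limsup_{h\to0}\E_{E,\alpha}\Big|\sum_{n_m=n}\zeta_e(\mu'_m-E)-r_n\int\zeta_e\Big|^2\le r_n\sup_e\int\zeta_e^2.
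\end{equation}
\end{prop}

\begin{proof}
Fix $E$, and put $u_m=h^{1-\kappa}(\mu_m-E)$. The variable $\alpha\cdot w(I)$ has a compactly supported density $q(\cdot\,;I)$, which is continuous in all arguments. Hence
\[
\E_\alpha\zeta_e(\mu'_m-E)=h^{1-\kappa}\Big(q(-u_m;hm)\int\zeta_e+o(1)\Big).
\]
The left side vanishes unless $u_m=O(1)$, and in that case $K(hm)=e+o(1)$. By \eqref{equi}, the sum of these expectations over $n_m=n$ tends to $r_n\int\zeta_e$, uniformly in $E$.

We expand the square of the sum. In the same way, the diagonal terms tend to $r_n\int\zeta_e^2$.

Next consider pairs whose angles are at distance at least $\delta/2$, selected by a continuous cutoff. The vectors $w(hm)$ and $w(hm')$ are uniformly independent, so the two random shifts have a continuous joint density. Applying \eqref{equi} in both indices shows that these pairs contribute at most $(r_n\int\zeta_e)^2+o(1)$.

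By Proposition \ref{pairs}, the remaining pairs contribute $O(\delta)+o(1)$ on average over $E$. We conclude by letting $\delta\to0$.
\end{proof}

We now introduce the second displacement. Let $S\ge1$ be an integer, and partition $\cC$ into cells $Q_a$ of diameter less than $\delta/2$. For small $h$, each $s_m$ is close to exactly one cell, whose label we denote by $a(m)$. Let the $z_a$ be independent of each other and of $E$ and $\alpha$, with a fixed smooth radial density on the unit disc. For any real $\lambda$, define
\begin{equation}\label{second}
\mu''_m=\mu'_m+S\,K(hm)\operatorname{Re}\big(z_{a(m)}e^{i\lambda s_m}\big).
\end{equation}
Given a non-negative $\phi\in C_c^1(\R)$, put $A(E)=\exp\big(-\sum_mn_m\phi(\mu''_m-E)\big)$.

\begin{prop}\label{poisson}
For any measurable functions $B_h(E,\alpha)$ with values in $[0,1]$, we have
\begin{equation}\label{poissoneq}
\limsup_{h\to0}\E_{\alpha,z}\Big|\E_E\big[(A(E)-\hat\cP_r(\phi))B_h(E,\alpha)\big]\Big|^2\le C_\phi S^{-1/2}+C_{\phi,S}\,\delta.
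\end{equation}
\end{prop}

\begin{proof}
Only indices with $|\mu'_m-E|\le L$ affect $A(E)$, where $L$ depends on $\phi$ and $S$. Call these indices \emph{active} at $E$.

The law of $\operatorname{Re}(z_ae^{i\lambda s})$ does not depend on $\lambda s$, and it has a smooth density. Let $\zeta_{n,e}$ be the convolution of $1-e^{-n\phi}$ with this density dilated by $Se$. Then $\int\zeta_{n,e}=\int(1-e^{-n\phi})$ and $0\le\zeta_{n,e}\le C_\phi/S$. For active $m$ we have
\[
p_m:=\E_z\big(1-e^{-n_m\phi(\mu''_m-E)}\big)=\zeta_{n_m,h^2E}(\mu'_m-E)+o(1).
\]
The expected number of active indices is $O(L)$. Set $\bar A(E)=\prod_m(1-p_m)$. Since $|\bar A-\exp(-\sum p_m)|\le\sum p_m^2$, Proposition \ref{variance} gives
\begin{equation}\label{Abar}
\limsup_{h\to0}\E_{E,\alpha}|\bar A(E)-\hat\cP_r(\phi)|\le C_\phi S^{-1/2}.
\end{equation}

We write the square in \eqref{poissoneq} using an independent copy $E'$ of $E$. By Proposition \ref{pairs}, the probability that two indices active at the same energy share a cell is at most $C_L\delta+o(1)$.

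Each cell carries $O(\delta h^{-2})$ indices, and there are $O(h^{-2})$ indices in all. So the probability that an index active at $E$ shares a cell with one active at $E'$ is $O(L^2\delta)$.

Outside these events, all the relevant variables $z_{a(m)}$ are independent. In that case
\[
\E_z\big[(A(E)-\hat\cP_r(\phi))(A(E')-\hat\cP_r(\phi))\big]=(\bar A(E)-\hat\cP_r(\phi))(\bar A(E')-\hat\cP_r(\phi)).
\]
As $B_h$ does not depend on $z$, the claim follows from \eqref{Abar}.
\end{proof}

\section{Spectral theory}

Take $\lambda$ and $V$ from Proposition \ref{Vprop}, with $0<\eta<1$, and consider the perturbation
\begin{equation}\label{fh}
f_h=h^{1+\kappa}W+h^2SV.
\end{equation}
The next result says that its spectrum consists essentially of the numbers $\mu''_m$, together with a set that does not depend on $z$.

\begin{prop}\label{spectral}
There is a finite multiset $\cR\subset\R$, depending on $h$ and $\alpha$ but not on $z$, with the following property. For non-negative $\phi\in C^1_c(\R)$, put $B_h(E,\alpha)=\exp(-\sum_{x\in\cR}\phi(x-E))$. Then
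\begin{equation}
\limsup_{h\to0}\ \sup_{\alpha,z}\Big|\widehat{\cL_h(e^{-f_h}g)}(\phi)-\E_E\big[A(E)B_h(E,\alpha)\big]\Big|\le C_\phi S\sqrt\eta.
\end{equation}
\end{prop}

\begin{proof}
We truncate the operators, replace $V$ by a time average, and then compare the result with a block diagonal operator.

Choose a smooth non-decreasing function $F$ on $[0,\infty)$, with $F(t)=t$ on $[1/2,3]$ and $F'$ supported in $[1/4,4]$. Set $\tilde F(t)=h^{-2}F(h^2t)$ and $P_f=\tilde F(\Delta_f)$. The operators $P_f$ and $\Delta_f$ have the same eigenvalues in $(h^{-2}/2,3h^{-2})$. By Weyl's law, $P_f-\tilde F(\infty)$ has rank $O(h^{-2})$.

Let $f=h^{1+\kappa}W$, take $J$ from Proposition \ref{quasi}, and put $\Pi=1-JJ^*$. Write $F-F(\infty)$ as the restriction of a Fourier integral of a Schwartz function, and apply Duhamel's formula. This shows that \eqref{intertwine} persists when $\tilde F$ is applied to both operators. Thus
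\begin{equation}\label{blocks}
P_f=J\diag(\tilde F(\mu'_m))J^*+\Pi P_f\Pi+O(h^\kappa).
\end{equation}
We let $\cR$ be the multiset of eigenvalues of $\Pi P_f\Pi$ on the range of $\Pi$ that lie below $3h^{-2}$.

By the functional calculus,
\[
P_{f_h}=P_f+S\Op\big(F'(p)pV\big)+O(h).
\]
Let $V^T=T^{-1}\int_0^TV^\sharp\circ\Phi^t\,dt$, extended to $T^*M\setminus0$ as a function homogeneous of degree zero. On $\cK$, the flows are uniformly Diophantine, so $V^T\to\av V$ uniformly. We fix $T$ so large that $|V^T-\av V|<\eta$ there for all $z$. The complement of $\cK$ is invariant, so Jensen's inequality and \eqref{Vbounds} give
\begin{equation}\label{off}
\int_{S^*M\setminus\cK}|V^T|^2<\eta.
\end{equation}

Since $V^T$ is an average of $V$ along the flow, $V-V^T=Xu$ for a smooth function $u$ on $S^*M$. Consequently $F'(p)p(V-V^T)=\{F(p),a\}$ for a real symbol $a$ of compact support. Conjugating by $\exp(\pm ihS\Op(a))$, with the appropriate sign, we find that $P_{f_h}$ is unitarily equivalent to an operator
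\begin{equation}\label{G}
G=P_f+\Op(B)+O(h),\qquad B=S\,F'(p)\,p\,V^T.
\end{equation}

For $I$ with angle $s$ near $Q_a$, set $\beta(I)=SF'(K)K\operatorname{Re}(z_ae^{i\lambda s})$. Define
\[
Z=\Op(B)-J\diag(\beta(hm))J^*.
\]
On the cone over $\cK$ we have $|\beta|\le CS$ and $|B-\beta|\le CS\eta$. By \eqref{egorov}, it follows that $h^2\|ZJ\|_{HS}^2\le CS^2\eta^2+o(1)$. We also have
\[
\|Z\Pi\|_{HS}^2=\|\Op(B)\|_{HS}^2-\|\Op(B)J\|_{HS}^2.
\]
After multiplication by $(2\pi h)^2$, the first term on the right tends to $\int B^2$. By \eqref{egorov} and a Riemann sum over $\tilde\cM$, the second becomes the integral of $B^2$ over the cone on $\cK$, up to an error $O(S^2\eta)+o(1)$. Together with \eqref{off}, this yields
\begin{equation}\label{HS}
h^2\|Z\|_{HS}^2\le CS^2\eta+o(1).
\end{equation}

Now let
\[
G'=J\diag\big(\tilde F(\mu'_m)+\beta(hm)\big)J^*+\Pi P_f\Pi.
\]
Near $[h^{-2},2h^{-2}]$, the spectrum of $G'$ consists of $\cR$ and the $\mu''_m$, the latter with multiplicities $n_m$. By \eqref{blocks} and \eqref{G}, we have $G-G'=Z+O(h^\kappa)$. Both $G$ and $G'$ equal $\tilde F(\infty)$ off a common subspace of dimension $O(h^{-2})$. Hence \eqref{HS} bounds the trace norm of $G-G'$ by $(CS\sqrt\eta+o(1))h^{-2}$.

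By Lidskii's inequality \cite{bhatia}, the ordered eigenvalues $x_j$ and $x_j'$ of the two operators on that subspace satisfy the same bound for $\sum_j|x_j-x'_j|$. Finally,
\[
\E_E\Big|e^{-\sum\phi(x_j-E)}-e^{-\sum\phi(x'_j-E)}\Big|\le h^2\|\phi'\|_{L^1}\sum_j|x_j-x'_j|,
\]
which completes the proof.
\end{proof}

\section{Main results}

By a \emph{scheme} we mean a choice of $\kappa$, $S$, $(W_j)$ and $(V_a)$, with the functions chosen as in Remark \ref{dense}. There are countably many schemes. Each defines by \eqref{fh} a random function $f_h$, which lies in the span of finitely many $e_k$ and tends to $0$ uniformly in $(\alpha,z)$.

\begin{prop}\label{local}
For every smooth metric $g$ and every $\epsilon>0$, there are a scheme and a rational pair $r$ with $|r-\rho(g)|<\epsilon$, such that
\begin{equation}\label{localeq}
\limsup_{h\to0}\E_{\alpha,z}\,D\big(\cL_h(e^{-f_h}g),r\big)<\epsilon.
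\end{equation}
\end{prop}

\begin{proof}
If $\rho(g)=0$, take $r=0$, for which $D$ vanishes identically. Otherwise, choose the families by Lemma \ref{choice} and the $W_j$ by Proposition \ref{Wprop}.

Let $\nu$ be the law of $\sum_{x\in\cR}\delta_{x-E}$, for fixed $\alpha$. Then
\[
\widehat{\cP_r*\nu}(\phi)=\hat\cP_r(\phi)\,\E_EB_h(E,\alpha).
\]
Propositions \ref{poisson} and \ref{spectral} therefore give
\[
\limsup_{h\to0}\E_{\alpha,z}\Big|\widehat{\cL_h(e^{-f_h}g)}(\phi)-\widehat{\cP_r*\nu}(\phi)\Big|
\le\big(C_\phi S^{-1/2}+C_{\phi,S}\delta\big)^{1/2}+C_\phi S\sqrt\eta.
\]
Only finitely many $\phi_k$ are needed to control $d$ to a given accuracy. For these, we make the right side small by choosing $S$, then $\delta$, and then $\eta$. Since $D$ is Lipschitz in $r$, we may replace $r$ by a nearby rational pair.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We first note that $\rho(g)$ is measurable. Indeed, $\rho_n(g)>t$ holds exactly when there are finitely many KAM families with the required total volume. This set of metrics is the projection of a Borel subset of a Polish space, so it is universally measurable.

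Fix $\epsilon>0$. For a given scheme and a given $r$, condition \eqref{localeq} is a Borel condition on $g$. By Proposition \ref{local}, we can partition the probability space into countably many measurable sets, on each of which one scheme and one pair $r$ work.

Let $\mathcal G$ be one of these sets. Condition on the $X_k$ that its scheme does not involve. The measure $1_{\mathcal G}\,d\mathbb P$ then has an integrable density in the remaining finitely many variables. Translation is continuous on $L^1$, so translation by $f_h$ changes this measure by $o(1)$ in total variation. Since $D\le1$, we obtain
\[
\int_{\mathcal G}D(\cL_h(g),r)\,d\mathbb P=\int_{\mathcal G}\E_{\alpha,z}D\big(\cL_h(e^{-f_h}g),r\big)\,d\mathbb P+o(1).
\]
By \eqref{localeq} and Fatou's lemma, the upper limit of the right side is at most $\epsilon\,\mathbb P(\mathcal G)$. Summing over the partition, and using $|r-\rho(g)|<\epsilon$, we arrive at
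\[
\limsup_{h\to0}\E\,D(\cL_h(g),\rho(g))\le C\epsilon.
\]
As $\epsilon$ is arbitrary, this completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{ae}]
Put $D_j=D(\cL_{2^{-j/2}}(g),\rho(g))$. Theorem \ref{main} and Fatou's lemma show that, almost surely,
\[
\liminf_{n\to\infty}\frac1n\sum_{j\le n}D_j=0.
\]
Choose $n_i$ with $n_i/n_{i-1}\to\infty$ at which this average is below $4^{-i}$. Retain those $j\in(n_{i-1},n_i]$ for which $D_j\le2^{-i}$. The retained set has upper density one, and $D_j\to0$ along it.

Suppose that $\cL$ is a limit along this set. Then $\cP_{\rho(g)}*\nu_j\to\cL$ for suitable laws $\nu_j$. These laws are tight, being dominated by a convergent sequence. Passing to a subsequence gives $\cL=\cP_{\rho(g)}*\nu$, and \eqref{void} follows from independence.
\end{proof}

It remains to treat the integrable case.

\begin{proof}[Proof of Theorem \ref{revolution}]
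Away from the poles, write $g=\varrho(t)^2(dt^2+d\varphi^2)$. Let $c>0$ be a regular value of $\varrho$, and let $(t_-,t_+)$ be a component of $\{\varrho>c\}$. These determine two invariant tori, with Clairaut constants $\pm c$, which are exchanged by $\iota$. They have folds over the parallels $t=t_\pm$, and they have homogeneous action-angle coordinates. By Sard's theorem, such tori fill $S^*S^2$ up to a null set. Up to sign, their rotation number is
\[
\Theta=\frac1\pi\int_{t_-}^{t_+}\frac{c\,dt}{\sqrt{\varrho(t)^2-c^2}}.
\]

Locally, $\Theta$ depends smoothly on the metric and on $c$. Increasing $\varrho$ inside $(t_-,t_+)$ decreases $\Theta$ at a nonzero rate. By density, the derivative of $\Theta$ in some direction $e_k$ is nonzero, and this remains true in a neighbourhood. Countably many such neighbourhoods cover all the tori of all the metrics. Since $X_k$ has a density, Fubini's theorem shows that, for almost every $g$, almost every torus has Diophantine rotation number. These tori form countably many KAM families with $R=0$. Thus
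\begin{equation}\label{full}
\rho(g)=\big(0,\operatorname{Area}(S^2,g)/8\pi\big)\quad\text{almost surely.}
\end{equation}

In Section 3 we may take $\Omega$ to be an annulus about a caustic, $y$ to be a function of $t$, and $\chi_0=1$. All the perturbations are then rotation invariant. The proof of Theorem \ref{main} therefore applies within this class, and $D(\cL_h(g),\rho(g))\to0$ in probability.

Every sequence $h\to0$ has a subsequence along which this convergence is almost sure. By Weyl's law, the laws $\cL_h(g)$ are tight, and every limit has intensity at most $\operatorname{Area}(S^2,g)/4\pi$. As in the previous proof, a limit along the subsequence has the form $\cP_{\rho(g)}*\nu$. By \eqref{full}, the first factor already accounts for the whole intensity, so $\nu$ is the law of the empty process. This proves the convergence in probability.

Finally, opposite angular momenta have the same eigenvalues, and angular momentum zero contributes only $O(h^{-1})$ of them. This gives the last assertion of the theorem.
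\end{proof}

\end{document}
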